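\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\newtheorem{ques}[prop]{Question}

\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}

\begin{document}

\title{Almost K\"ahler-Einstein manifolds which are not Fano}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every even dimension $2n\ge 14$ we construct a closed simply connected symplectic manifold which is not homeomorphic to any Fano manifold, although it has compatible metrics for which $\Ric(g)-g$ and $\nabla J$ are arbitrarily small together with their derivatives. Thus Sekigawa's integrability theorem has no pinching version, and bounds on the Ricci curvature and the volume do not suffice to deform an almost integrable complex structure to a K\"ahler one. On these manifolds the supremum of Perelman's entropy over compatible metrics is the K\"ahler-Einstein value, and it is not attained. As a further application, we obtain in every dimension at least $12$ a closed manifold which is almost Ricci-flat with bounded diameter and non-collapsed volume, but has no metric of non-negative Ricci curvature.
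\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Let $(M,\omega)$ be a closed symplectic manifold of dimension $2n$ with $[\omega]=2\pi c_1(M,\omega)$. Each compatible almost complex structure $J$ defines an almost K\"ahler metric $g=\omega(\cdot,J\cdot)$, and $(M,J)$ is a Fano manifold if $J$ is integrable. Near a K\"ahler-Einstein (KE) metric the effect of deforming $J$ is well understood. The nearby complex structures can be made compatible with $\omega$, they are parameterized by the Kuranishi map, and on each of them the K\"ahler-Ricci flow converges to a KE metric with the same value of Perelman's entropy \cite{SW15,TZZ}. Tian, Zhang and Zhu \cite{TZZ} extend this picture to K\"ahler-Ricci solitons. These results start from a smooth model and measure the distance to it in $C^k$. One would like to replace this hypothesis by an intrinsic one, namely that the equations of a KE structure hold approximately.

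A theorem of Sekigawa \cite{Se87} is the exact case: a closed almost K\"ahler manifold with $\Ric(g)=g$ is K\"ahler. So suppose that
\begin{align}\label{pinching}
|\Ric(g)-g|+|\nabla J|\le\epsilon
\end{align}
for a small $\epsilon$. Is $M$ then a Fano manifold? If $\epsilon$ may depend on a bound for the sectional curvature, the answer is yes by compactness (cf. Remark \ref{curvature}). It is also yes for $n=2$ \cite{OO96}. In general, (\ref{pinching}) bounds the diameter, the volume is a fixed topological number, and the Nakano vanishing theorem, which removes the obstructions in Kuranishi's theory, uses only the positivity of the Ricci curvature. Nevertheless the answer is no.

\begin{theo}\label{main}
For every $n\ge7$ there is a closed simply connected symplectic manifold $(M^{2n},\omega)$ with $H^2(M,\mathbb Z)\cong\mathbb Z$ and $[\omega]=2\pi c_1(M,\omega)$ which has the following properties.
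\begin{enumerate}
\item For any $\epsilon>0$ and any integer $k\ge0$ there is a compatible almost complex structure $J$ whose metric $g$ satisfies
$$\sum_{i=0}^k\big(|\nabla^i(\Ric(g)-g)|_g+|\nabla^{i+1}J|_g\big)\le\epsilon\quad{\rm on}~M.$$
Moreover, $(g,J)$ is KE outside a set of volume less than $\epsilon$.
\item $M$ is not homeomorphic to any Fano manifold. In particular, $\omega$ is not a K\"ahler form for any complex structure.
\end{enumerate}
\end{theo}

Hence there is no pinching constant in Sekigawa's theorem, even if it is allowed to depend on $(M,\omega)$ and the Nijenhuis tensor is assumed to be small as well. Non-K\"ahler symplectic manifolds with $[\omega]=2\pi c_1$ were found by Reznikov and Fine-Panov \cite{Re93,FP10} among the twistor spaces of hyperbolic manifolds. Those have infinite fundamental group, so they carry no metric of positive Ricci curvature.

The entropy does not distinguish our manifolds from KE manifolds either. We write Perelman's entropy as
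$$\mu(g)=\inf_f\int_M\Big[\frac12\big(R+|\nabla f|^2\big)+f-2n\Big]\frac{e^{-f}}{(2\pi)^n}\,dv_g,$$
where $R$ is the Riemannian scalar curvature and $\int_Me^{-f}dv_g=(2\pi)^n$. A KE metric with $\Ric(g)=g$ has entropy $\log(c_1^n/n!)-n$.

\begin{cor}\label{entropy}
Let $(M,\omega)$ be as in Theorem \ref{main}. Then the supremum of $\mu(g)$ over all compatible metrics is $\log(c_1^n/n!)-n$, and it is not attained.
\end{cor}

The construction also works when $c_1=0$, where it has a purely Riemannian consequence. By Anderson's compactness theorem \cite{An90}, a closed manifold with sufficiently small Ricci curvature is diffeomorphic to a Ricci-flat one, provided that its diameter is bounded above and its injectivity radius below. Collapsed counterexamples were given in \cite{An92}. In dimension four, the case where only the volume is bounded below was studied by Brendle-Kapouleas \cite{BK17}, Kapovitch-Lott \cite{KL19} and Ozuch \cite{Oz22}. We show that in high dimensions such a volume bound is not enough.

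\begin{theo}\label{flat}
For every $m\ge12$ there are a closed $m$-dimensional manifold $N$ and metrics $g_i$ on $N$ such that
$$\sup_N|\Ric(g_i)|_{g_i}\to0,\qquad{\rm diam}(N,g_i)\le1,\qquad{\rm vol}(N,g_i)\ge v>0,$$
while $N$ admits no metric of non-negative Ricci curvature. For $m=12$, $N$ is simply connected and admits no metric of non-negative scalar curvature.
\end{theo}

In contrast, a non-collapsed manifold of bounded diameter and almost non-negative curvature does carry a metric of non-negative curvature in the case of the Ricci curvature in dimension three \cite{Si09}, and in the case of the curvature operator in all dimensions \cite{BCW19}.

We outline the proof. We take a weighted complete intersection $Y$ with a single node and show that it has a singular KE metric. Replacing the node by a Lagrangian sphere, as in \cite{STY02}, gives the symplectic manifold $M$. The Hilbert polynomial of $Y$ can be read from the topology of $M$. By an argument from Fujita's theory of the $\Delta$-genus \cite{Fu90}, no smooth Fano or Calabi-Yau variety has this Hilbert polynomial. On the other hand, a \emph{neighborhood} of the node can be smoothed holomorphically. We solve the KE equation exactly on this local smoothing, with boundary values taken from $Y$, and cut off at a fixed distance from the node. All errors then lie in a region of bounded geometry and tend to zero smoothly. Unlike the usual gluing constructions (cf. \cite{Sp14,BR15}), this needs no expansion of the singular metric such as the one in \cite{HS17}. We use only that its potential is bounded.

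Global obstructions to smoothing nodes are classical for Calabi-Yau threefolds \cite{Fr86}. They do not occur on Fano threefolds \cite{Na97}, and \cite{FL22} studies them in higher dimensions. Singularities forced by the weights of a weighted projective space were used by Catanese \cite{Ca89} for surfaces of general type. Our examples leave open the following.

\begin{ques}
Does (\ref{pinching}) with a small $\epsilon$ imply that $M$ is diffeomorphic to a Fano manifold when $3\le n\le6$?
\end{ques}

The paper is arranged in the following way. Section 1 introduces the variety $Y$, and Section 2 gives its KE metric. In Section 3 we solve the local problem (cf. Proposition \ref{local}), and in Section 4 we construct the almost K\"ahler metrics (cf. Proposition \ref{gluing}). Section 5 excludes Fano and Calabi-Yau structures on $M$ (cf. Proposition \ref{non-kahler}). Theorem \ref{main} and Corollary \ref{entropy} are proved in Section 6, and Theorem \ref{flat} in Section 7.

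\section{A weighted complete intersection with one node}

In this section, we define $Y$ and compute its Hilbert polynomial. Fix coprime integers $3\le a<b$ and an integer $n\ge(a-1)(b-1)$. Then $n\ge6$. Put
$$d=ab,\qquad\lambda=n-(a-1)(b-1)\ge0.$$
Let $x=(x_0,\dots,x_n)$, $y$, $z$ be variables of weights $1$, $a$, $b$ respectively. Let $Q(x)=\sum x_i^2$, and choose a form $F(x)$ of degree $d$ such that $\{F=0\}$ and $\{Q=F=0\}$ are smooth complete intersections in $\mathbb P^n$. Define
\begin{align*}
W=\{y^b+z^a=F(x)\}\subset\mathbb P(1^{n+1},a,b),\qquad Y=\{Q(x)=0\}\subset W.
\end{align*}

The affine cone over $W$ is smooth away from the origin. There $\C^*$ acts freely, because $a$ and $b$ are coprime and $x=0$ implies $yz\ne0$. So $W$ is a smooth weighted hypersurface of dimension $n+1$ in the sense of Mori \cite{Mo75}, and the following facts from that paper apply. The sheaf $H=\mathcal O_W(1)$ is an ample line bundle which generates ${\rm Pic}(W)$. Its section ring is
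$$\mathcal R=\C[x,y,z]/(y^b+z^a-F),$$
and
\begin{align}\label{degrees}
H^{n+1}=1,\qquad K_W=-(\lambda+2)H.
\end{align}
In particular $W$ is Fano, so it is simply connected and $H^2(W,\mathbb Z)$ is generated by $h=c_1(H)$. By the Euler sequence, the rational Pontryagin classes of $W$ are multiples of powers of $h^2$. By adjunction, $K_Y=-\lambda H|_Y$.

\begin{lem}\label{node}
The set $\{x=0\}\cap W$ is a single point $p$, and $Y$ is smooth away from $p$. There is a frame $e$ of $H$ near $p$ such that $x_0/e,\dots,x_n/e$ are holomorphic coordinates on $W$. In particular, $p$ is a node of $Y$.
\end{lem}

\begin{proof}
The curve $\{y^b+z^a=0\}\setminus\{0\}$ is a single $\C^*$-orbit. Choose integers $i,j$ with $ia+jb=1$ and put $e=y^iz^j$. Then $e$ is a coordinate on this orbit. Since $d(y^b+z^a)\ne0$ along the orbit, $(x,e)$ are local coordinates on the affine cone over $W$. This gives the statements at $p$.

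At a point of the cone over $Y$ with $x\ne0$ we have $dQ\ne0$. If $(y,z)\ne0$, then $d(y^b+z^a-F)$ is independent of $dQ$. If $y=z=0$, then $Q=F=0$, and $dF$ is independent of $dQ$ by the choice of $F$.
\end{proof}

The Hilbert polynomial of $Y$ is
$$P(m)=\chi(W,mH)-\chi(W,(m-2)H).$$

\begin{lem}\label{hilbert}
We have
\begin{align}\label{P12}
P(1)=n+1,\qquad P(2)=\binom{n+2}2-1.
\end{align}
If $\lambda>0$, then $m=0$ is the only integer $m>-\lambda$ with $P(m)=1$. If $\lambda=0$, then $P(0)=1+(-1)^n$.
\end{lem}

\begin{proof}
For an integer $m>-\lambda$, the Kodaira vanishing theorem and (\ref{degrees}) give
$$P(m)=\dim(\mathcal R/Q\mathcal R)_m.$$
Since $a,b\ge3$, the variables $y,z$ do not occur in degrees $1$ and $2$. This proves (\ref{P12}). The dimension is $0$ for $m<0$ and $1$ for $m=0$. For $m\ge1$ it is at least $n+1$, since $\C[x]$ is a direct summand of the $\C[x]$-module $\mathcal R$. Finally, if $\lambda=0$ then $P(0)=\chi(\mathcal O_W)-\chi(K_W)=1-(-1)^{n+1}$.
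\end{proof}

\section{K\"ahler-Einstein metrics on $Y$}

In this section, we show that $Y$ has a KE metric when $n\le ab$.

\begin{defi}\label{KE}
A KE metric on $Y$ is a Hermitian metric on $H|_Y$ with the following property. For every local holomorphic frame $e$, the weight $\phi=-\log|e|^2$ is locally bounded, and away from $p$ it is smooth, strictly plurisubharmonic and satisfies
\begin{align}\label{KE-equation}
(\ddb\phi)^n=c\,\exp(-\lambda\phi)\,(\sqrt{-1})^{n^2}\Omega\wedge\overline\Omega.
\end{align}
Here $c>0$ is a constant and $\Omega$ is the frame of $K_Y=-\lambda H|_Y$ induced by $e$. We write $\omega_Y=\ddb\phi$. Then $\Ric(\omega_Y)=\lambda\omega_Y$ on $Y\setminus\{p\}$.
\end{defi}

Let $(C,\Delta)$ be a log Fano pair. For a divisorial valuation $v$, let $A(v)$ be its log discrepancy and $S(v)$ the expected vanishing order of $-(K_C+\Delta)$ along $v$. The pair is K-semistable if and only if $A\ge S$, and it is uniformly K-stable if and only if $A\ge\delta S$ for some $\delta>1$ \cite{Fu19,BJ20}. We need two further known results.
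\begin{enumerate}
\item[(a)] Let $V$ be a KE Fano manifold of dimension $n-1$ with $-K_V\sim_{\mathbb Q}\rho L$, where $L$ is an ample line bundle and $0<\rho\le n$. Let $C$ be the projective cone over $(V,L)$ and $D$ its divisor at infinity. Then $(C,(1-\frac\rho n)D)$ is K-semistable \cite{LL19,LZ22}.
\item[(b)] A uniformly K-stable log Fano pair has a weak KE metric \cite{LTW22}. Weak KE metrics have bounded potentials, and on a $\mathbb Q$-Fano variety they are smooth K\"ahler metrics on the regular part \cite{BBEGZ}.
\end{enumerate}

\begin{prop}\label{existence}
If $(a-1)(b-1)\le n\le ab$, then $Y$ has a KE metric.
\end{prop}

\begin{proof}
A node is a canonical singularity. So for $\lambda=0$ this is the theorem of Eyssidieux-Guedj-Zeriahi on singular Ricci-flat metrics \cite{EGZ09}. Suppose that $\lambda>0$.

Let $C=\{Q(x)=0\}\subset\mathbb P(1^{n+1},d)$, with last coordinate $w$. This is the projective cone over the smooth quadric $V\subset\mathbb P^n$ polarized by $L=\mathcal O_V(d)$. We have $-K_V\sim_{\mathbb Q}\rho L$ with
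$$\rho=\frac{n-1}d<1.$$
The divisors $D_1=\{w=0\}$ and $D_2=\{w=F\}$ are smooth, meet transversally and avoid the vertex of $C$, which is log terminal. They are exchanged by the automorphism $w\mapsto F-w$. For rational $\beta$ put
$$\Delta_\beta=\Big(1-\frac\beta b\Big)D_1+\Big(1-\frac\beta a\Big)D_2.$$
The finite map $\pi:Y\to C$ given by $w=y^b$ is, away from the vertex, the extraction of a $b$-th root of $w$ and an $a$-th root of $F-w$. Thus
\begin{align}\label{crepant}
K_Y=\pi^*(K_C+\Delta_1).
\end{align}

Set
$$\gamma=\frac1a+\frac1b,\qquad\beta_0=\frac{1-\rho}\gamma,\qquad\beta_1=\frac{1+\rho/n}\gamma.$$
Since $-K_C\sim_{\mathbb Q}(1+\rho)D_1$, we get
\begin{align}\label{class}
-(K_C+\Delta_\beta)\sim_{\mathbb Q}(\beta-\beta_0)\gamma D_1.
\end{align}
Note that $(1-\beta_0)\gamma=\lambda/d>0$, $\gamma<1$ and $\rho/n<1/d<a/b$. Hence
$$0<\beta_0<1<\beta_1<a.$$

Write $A_\beta$ and $S_\beta$ for the invariants of $(C,\Delta_\beta)$. The function $A_\beta(v)$ is affine in $\beta$, and $A_0\ge0$ because $(C,D_1+D_2)$ is log canonical. The coefficients of $\Delta_{\beta_1}$ are positive with sum $1-\rho/n$. So $\Delta_{\beta_1}$ is a convex combination of $(1-\frac\rho n)D_1$ and $(1-\frac\rho n)D_2$, and (a) gives $A_{\beta_1}\ge S_{\beta_1}$. By (\ref{class}), it follows that
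$$A_1\ge\frac1{\beta_1}A_{\beta_1}\ge\frac1{\beta_1}S_{\beta_1}=\frac{1-\beta_0/\beta_1}{1-\beta_0}\,S_1.$$
The last factor is greater than one. Thus $(C,\Delta_1)$ is uniformly K-stable, and it has a weak KE metric by (b). By (\ref{crepant}), the pull-back is a weak KE metric with bounded potentials on the $\mathbb Q$-Fano variety $Y$. It is smooth away from $p$, again by (b).
\end{proof}

\section{The Monge-Amp\`ere equation on the local smoothing}

In this section, we extend a KE metric near a node to the nearby smooth fibers. The argument is local, and it works for every $n\ge3$ and every real $\lambda$.

We denote the coordinates in Lemma \ref{node} again by $x\in\C^{n+1}$. Let $\Omega_t$ be the holomorphic volume form on the smooth part of $\{Q=t\}$ defined by $dx_0\wedge\dots\wedge dx_n=dQ\wedge\Omega_t$. For a semipositive $(1,1)$-form $\alpha$ on $\{Q=t\}$ put
$$\D_t(\alpha)=\Big(\frac{\alpha^n}{(\sqrt{-1})^{n^2}\Omega_t\wedge\overline{\Omega}_t}\Big)^{\frac1n}.$$
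By Minkowski's determinant inequality,
\begin{align}\label{minkowski}
\D_t(\alpha+\alpha')\ge\D_t(\alpha)+\D_t(\alpha').
\end{align}
The form $\Omega_0$ generates $K_Y$ at $p$. So there is a nowhere vanishing holomorphic function $u$ near a closed ball $\overline B_{r_0}\subset\C^{n+1}$ such that (\ref{KE-equation}) reads
\begin{align}\label{central}
\D_0(\ddb\phi)^n=|u|^2\exp(-\lambda\phi)\quad{\rm on}~\{Q=0\}\cap\overline B_{r_0}\setminus\{0\}.
\end{align}
Let $C_0$ be the supremum of $|\phi|$ on this set. Choose a smooth extension $\tilde\phi$ of $\phi$ to $\overline B_{r_0}\setminus\{0\}$ with $|\tilde\phi|\le C_0+1$.

For $0<r<r_0$ and $0\le t<r^2$ we write
$$s=\frac{|x|}r,\qquad V_t=\{Q=t,~s\le1\}.$$
If $t>0$, then $V_t$ is a compact complex manifold with smooth boundary, and $0\notin V_t$.

\begin{prop}\label{local}
Let $r$ be sufficiently small. Then for $0<t<r^2$ there are smooth strictly plurisubharmonic functions $\phi_t$ on $V_t$ such that
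\begin{align}\label{fiber}
\D_t(\ddb\phi_t)^n=|u|^2\exp(-\lambda\phi_t).
\end{align}
In particular, $\Ric(\ddb\phi_t)=\lambda\ddb\phi_t$. Moreover, for every $\delta>0$, $\phi_t-\tilde\phi$ tends to zero with all derivatives on $V_t\cap\{\delta\le s\le1-\delta\}$ as $t\to0$.
\end{prop}

For $\lambda>0$ the zeroth order term in (\ref{fiber}) has the wrong sign for the maximum principle. We overcome this by a barrier which is uniform in $t$.

\subsection{Existence and the $C^0$-estimate}

Since $|dQ|$ is a constant multiple of $|x|$, on $V_t$ we have
$$(\sqrt{-1})^{n^2}\Omega_t\wedge\overline\Omega_t=c_n|x|^{-2}(\ddb|x|^2)^n.$$
Also $\ddb|x|\ge\frac1{4|x|}\ddb|x|^2$. Thus, with $\sigma=1-\frac2n\ge\frac13$,
$$\D_t(\ddb s)\ge c_n'\,r^{-1-\sigma}s^{-\sigma}.$$

Choose a smooth bounded function $\kappa$ on $\mathbb R$ with $|\kappa'|\le1$ and $\kappa(v)=v$ for $|v|\le C_0+2$. Put
$$f(x,v)=|u(x)|^{2/n}\exp(-\lambda\kappa(v)/n),$$
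and let $\Lambda\ge1$ be an upper bound for $f$ and $|\partial_vf|$ on $\overline B_{r_0}\times\mathbb R$. We fix $r$ so small that
\begin{align}\label{barrier}
\D_t(\ddb s)\ge3\Lambda s^{-\sigma}\quad{\rm on}~V_t,~\forall~t\in(0,r^2).
\end{align}

We use the following theorem of Guan and Li \cite[Theorem 1.1]{GL10}. On a compact Hermitian manifold with smooth boundary, consider a complex Monge-Amp\`ere equation whose right-hand side is a smooth positive function of the point and of the unknown. If there is a smooth strictly plurisubharmonic subsolution, then there is a smooth strictly plurisubharmonic solution with the same boundary values.

Since $f$ is bounded, $\tilde\phi+K(s^2-1)$ is a subsolution of
\begin{align}\label{dirichlet}
\D_t(\ddb\phi_t)=f(x,\phi_t)~{\rm on}~V_t,\qquad\phi_t=\tilde\phi~{\rm on}~\partial V_t,
\end{align}
when $K=K(t)$ is large. So (\ref{dirichlet}) has a solution. Let $\phi_t$ be any one of them.

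\begin{lem}\label{C0}
$|\phi_t|\le C_0+2$. As a consequence, $\phi_t$ solves (\ref{fiber}).
\end{lem}

\begin{proof}
Since $\phi_t$ is plurisubharmonic, $\phi_t\le C_0+1$. At an interior minimum of $\phi_t-s$ we would have $\ddb\phi_t\ge\ddb s$, and then $f\ge3\Lambda$ by (\ref{barrier}). This is impossible. So the minimum is attained on the boundary, and $\phi_t\ge s-C_0-2$.
\end{proof}

\subsection{Convergence away from the node}

\begin{lem}\label{convergence}
For every $\delta_0>0$, $\phi_t-\tilde\phi$ tends to zero uniformly on $V_t\cap\{s\ge\delta_0\}$ as $t\to0$.
\end{lem}

\begin{proof}
Let $\eta>0$. Choose $\delta<\min\{\delta_0,1\}$ with $\eta|\log\delta|\ge2C_0+3$, and put $U_t=V_t\cap\{s\ge\delta\}$. By (\ref{central}) and continuity, for small $t$ the function $\tilde\phi$ is strictly plurisubharmonic on $U_t$ and
\begin{align}\label{approximate}
|\D_t(\ddb\tilde\phi)-f(x,\tilde\phi)|\le\eta\quad{\rm on}~U_t.
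\end{align}

Let $(\psi_1,\psi_2)$ be either $(\phi_t,\tilde\phi)$ or $(\tilde\phi,\phi_t)$, and set
$$m=\max_{U_t}\frac{\psi_1-\psi_2+\eta\log s}{2-s}.$$
We claim that $m\le3\eta$. We may assume that $m>0$. The numerator vanishes for $s=1$, and it is non-positive for $s=\delta$ by Lemma \ref{C0}. So $m$ is attained at an interior point. There the function
$$\psi_1-\psi_2+\eta\log s-m(2-s)$$
takes its maximum value, which is zero. Since $\log s$ is plurisubharmonic, at this point we have
$$\ddb\psi_2\ge\ddb\psi_1+m\ddb s,\qquad|\psi_1-\psi_2|\le2m+\eta|\log s|.$$
Then by (\ref{minkowski}), (\ref{barrier}), (\ref{dirichlet}) and (\ref{approximate}),
\begin{align*}
3\Lambda ms^{-\sigma}&\le\D_t(\ddb\psi_2)-\D_t(\ddb\psi_1)\\
&\le\Lambda(2m+\eta|\log s|)+\eta.
\end{align*}
Multiply by $s^\sigma/\Lambda$ and use $s^\sigma\le1$ and $s^\sigma|\log s|\le2$. We get $3m\le2m+3\eta$, which is the claim.

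The two choices of $(\psi_1,\psi_2)$ together give
$$|\phi_t-\tilde\phi|\le\eta(6+|\log s|)\quad{\rm on}~U_t$$
for all small $t$. Since $\eta$ is arbitrary, the lemma follows.
\end{proof}

For the derivatives we use Savin's small perturbation theorem \cite{Sa07}. Let $G(D^2v,v,\xi)=0$ be a degenerate elliptic equation on a ball which has $v=0$ as a solution. Suppose that $G$ is uniformly elliptic and smooth with bounded derivatives when $(D^2v,v)$ is near $(0,0)$. Then every viscosity solution with sufficiently small $C^0$-norm has arbitrarily small $C^{2,\alpha}$-norm on the ball of half the radius.

\begin{proof}[Proof of Proposition \ref{local}]
It remains to prove the smooth convergence near a point $q\in V_0$ with $0<s(q)<1$. Complete $Q$ to holomorphic coordinates $(Q,\xi_1,\dots,\xi_n)$ centered at $q$. Replacing $\xi_1$ by a suitable primitive, we may assume that
$$u\,dx_0\wedge\dots\wedge dx_n=dQ\wedge d\xi_1\wedge\dots\wedge d\xi_n.$$
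Then $\phi$ and all $\phi_t$, regarded as functions of $\xi$ on a fixed ball, solve the same equation
$$n!\det(\psi_{i\bar j})=\exp(-\lambda\psi).$$
By Lemma \ref{convergence}, $v_t=\phi_t-\phi$ tends to zero uniformly. It solves
$$n!\,{\det}_+(\phi_{i\bar j}+v_{i\bar j})-\exp(-\lambda(\phi+v))=0,$$
where ${\det}_+$ is the product of the positive parts of the eigenvalues. This equation satisfies Savin's hypotheses, because $\phi$ is smooth and strictly plurisubharmonic. Thus $v_t\to0$ in $C^{2,\alpha}$ on a smaller ball, and then in $C^\infty$ by the Schauder estimates. In these coordinates $\tilde\phi|_{V_t}$ also tends to $\phi$ smoothly. The proposition is proved.
\end{proof}

\section{Almost K\"ahler metrics on the symplectic smoothing}

In this section, we assume that $Y$ has a KE metric, and we attach the metrics of Proposition \ref{local} to it. Fix a small $r$ as in that proposition, and regard $B_r$ as a subset of $W$. Choose cut-off functions $\zeta_1,\zeta_2$ of $s$ such that
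$$\zeta_1=1~{\rm for}~s\le\tfrac15,\quad\zeta_1=0~{\rm for}~s\ge\tfrac25;\qquad\zeta_2=1~{\rm for}~s\le\tfrac35,\quad\zeta_2=0~{\rm for}~s\ge\tfrac45.$$

\subsection{The manifold $M$}

Let $M_t\subset W$ be the zero set of the $C^\infty$ section $Q-t\zeta_2e^2$ of $2H$. It coincides with $V_t$ on $\{s\le\frac35\}$, and with $Y$ outside $\{s<\frac45\}$. In a neighborhood of the shell
$$\Sigma=\{\tfrac15\le s\le\tfrac45\}$$
it converges smoothly to $Y$ as $t\to0$. So for small $t>0$ the section vanishes transversally, and $M_t$ is a closed manifold.

Fix a K\"ahler form $\hat\omega\in2\pi h$ on $W$. For small $t>0$, $M_t$ is a symplectic submanifold of $(W,\hat\omega)$ with normal bundle $2H|_{M_t}$. By Moser's theorem, the manifolds $(M_t,\hat\omega)$ are all symplectomorphic. We denote any one of them by $(M,\hat\omega)$. By (\ref{degrees}),
\begin{align}\label{chern}
c_1(M,\hat\omega)=\lambda h,\qquad\int_Mh^n=2.
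\end{align}
Interpolating linearly between two cut-off functions, we see in the same way that $(M,\hat\omega)$ does not depend on $r$.

\begin{lem}\label{topology}
$M$ is connected and simply connected, and $H^2(M,\mathbb Z)=\mathbb Zh$. The class $\hat A(M)$ is a polynomial in $h^2$, and
\begin{align}\label{index}
\int_M\exp\big((m+\tfrac\lambda2)h\big)\,\hat A(M)=P(m).
\end{align}
\end{lem}

\begin{proof}
The Lefschetz theorem for the ample divisor $Y$ in the manifold $W$ shows that $Y$ is connected and simply connected with $H^2(Y,\mathbb Z)\cong\mathbb Z$. The space $Y$ is obtained from $M$ by collapsing the vanishing sphere $V_t\cap\mathbb R^{n+1}$. So it is homotopy equivalent to $M$ with an $(n+1)$-cell attached. As $n\ge3$, $M$ has the same three properties. The class $h$ is a generator by (\ref{chern}).

Since the normal bundle is $2H$, we have
$$\hat A(M)=\hat A(W)\,\frac{\sinh h}h,$$
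which is a polynomial in $h^2$. The left side of (\ref{index}) is therefore
$$\int_W\exp\big((m+\tfrac\lambda2)h\big)\big(\exp(h)-\exp(-h)\big)\hat A(W).$$
By the Riemann-Roch theorem and (\ref{degrees}), this is $\chi(W,mH)-\chi(W,(m-2)H)$.
\end{proof}

\subsection{The metrics}

\begin{prop}\label{gluing}
For small $t>0$ there are almost K\"ahler structures $(\omega_t,J_t,g_t)$ on $M_t$ such that:
\begin{enumerate}
\item outside $\Sigma$ they are K\"ahler with $\Ric(g_t)=\lambda g_t$, and outside $B_r$ they coincide with the KE structure of $Y$;
\item near $\Sigma$ they converge smoothly to the KE structure of $Y$ as $t\to0$;
\item $(M_t,\omega_t)$ is symplectomorphic to $(M,\hat\omega)$.
\end{enumerate}
In particular, for every $i\ge0$,
\begin{align}\label{small}
\sup_{M_t}\big(|\nabla^i(\Ric(g_t)-\lambda g_t)|_{g_t}+|\nabla^{i+1}J_t|_{g_t}\big)\to0\quad{\rm as}~t\to0.
\end{align}
\end{prop}

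\begin{proof}
Define
\begin{align}\label{glued}
\omega_t=\begin{cases}
\ddb\big(\zeta_1\phi_t+(1-\zeta_1)\tilde\phi\big)&{\rm on}~M_t\cap\{s<\frac35\},\\
(\ddb\tilde\phi)|_{M_t}&{\rm on}~M_t\cap\{\frac25<s<1\},\\
\omega_Y&{\rm on}~M_t\setminus\{s\le\frac45\}.
\end{cases}
\end{align}
In the first line the operator $\ddb$ is that of $V_t$, and in the second line it is that of $\C^{n+1}$. The three forms agree on the overlaps, where $M_t$ is a complex submanifold. The corresponding Chern connections on $H|_{M_t}$ agree there as well. So $\omega_t$ is a closed form in the class $2\pi h$.

Each line of (\ref{glued}) is the restriction of a $(1,1)$-form. Restricting the associated symmetric tensors in the same way, we get a symmetric $2$-tensor $g_t'$ on $M_t$. Outside $\Sigma$, the pair $(\omega_t,g_t')$ is KE by Proposition \ref{local}. Near $\Sigma$ it converges smoothly to the KE structure of $Y$, by the same proposition. Hence for small $t$, $\omega_t$ is symplectic and $g_t'$ is positive definite.

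Define $T_t$ by $\omega_t=g_t'(T_t\cdot,\cdot)$, and put
$$J_t=T_t(-T_t^2)^{-\frac12},\qquad g_t=\omega_t(\cdot,J_t\cdot).$$
Then $J_t$ is compatible with $\omega_t$. This pointwise construction is smooth in $(\omega_t,g_t')$, and it returns the given complex structure and metric when the pair is K\"ahler. This proves (1) and (2), which imply (\ref{small}).

The form $\hat\omega$ tames $J_t$ outside $\Sigma$, where $J_t$ is induced from $W$. By (2), it tames $J_t$ on $M_t\cap\Sigma$ too when $t$ is small. Thus the segment from $\omega_t$ to $\hat\omega|_{M_t}$ consists of cohomologous symplectic forms, and Moser's theorem gives (3).
\end{proof}

\section{Non-existence of Fano and Calabi-Yau structures}

In this section, we show that the values (\ref{P12}) cannot occur on a smooth variety. Recall Fujita's inequality \cite[Theorem 4.2]{Fu90}: for an ample line bundle $L$ on an $n$-dimensional projective variety $X$,
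\begin{align}\label{delta-genus}
\dim{\rm Bs}|L|<n+L^n-h^0(X,L).
\end{align}
The next lemma is contained in Fujita's classification of polarized manifolds of $\Delta$-genus one. We give the proof, since it shows where smoothness is used.

\begin{lem}\label{fujita}
Let $L$ be an ample line bundle on a projective manifold $X$ of dimension $n\ge2$. If $L^n=2$ and $h^0(X,L)=n+1$, then
$$h^0(X,2L)\ge\binom{n+2}2.$$
\end{lem}

\begin{proof}
By (\ref{delta-genus}), the base locus $B$ of $|L|$ is finite. So $n$ general members of $|L|$ meet in a finite scheme of length $2$, whose Zariski tangent spaces have dimension at most one. Since $X$ is smooth, at each point of $B$ the differentials of the sections of $L$ span a space of dimension at least $n-1$. Hence $n-1$ general members are transversal along $B$. By Bertini's theorem they are transversal elsewhere. Their intersection $Z$ is a smooth curve, which is non-empty and connected because $L$ is ample.

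Let $\Phi:X\setminus B\to\mathbb P^n$ be the map given by $|L|$. The preimage of a general line is $Z\setminus B$, which is non-empty and connected. Suppose that $\Phi$ is not dominant. Then the closure of its image is a hypersurface, since it meets a general line. Its degree is at least two, since it lies in no hyperplane. So a general line meets the image in a finite set of at least two points, and its preimage is disconnected. This is a contradiction.

Thus $\Phi$ is dominant, and ${\rm Sym}^2H^0(X,L)\to H^0(X,2L)$ is injective.
\end{proof}

\begin{prop}\label{non-kahler}
Let $X$ be a compact K\"ahler manifold with a homotopy equivalence $X\to M$ which preserves the rational Pontryagin classes.
\begin{enumerate}
\item If $\lambda>0$, then $X$ is not Fano.
\item If $\lambda=0$, then $c_1(X)\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{topology}, $X$ is simply connected and $H^2(X,\mathbb Z)=\mathbb Zh$. So $X$ is projective, and it has an ample line bundle $L$ with $c_1(L)=\pm h$. By (\ref{chern}), $L^n=2$. Write $c_1(X)=jc_1(L)$. Since $w_2$ is a homotopy invariant,
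$$m=\frac{j-\lambda}2$$
is an integer. The class $\hat A(X)$ is the same polynomial in $c_1(L)^2$ as $\hat A(M)$ is in $h^2$. Thus the Riemann-Roch theorem and (\ref{index}) give
\begin{align}\label{shift}
\chi(X,kL)=\int_X\exp\big((k+\tfrac j2)c_1(L)\big)\hat A(X)=P(k+m),\quad\forall~k\in\mathbb Z.
\end{align}

Suppose that the proposition fails. In case (1) we have $j>0$, so $m>-\lambda$ and $P(m)=\chi(\mathcal O_X)=1$. Then $m=0$ by Lemma \ref{hilbert}. In case (2) we have $j=\lambda=0$, so again $m=0$. In both cases $kL-K_X$ is ample for $k\ge1$. By the Kodaira vanishing theorem, (\ref{shift}) and (\ref{P12}),
$$h^0(X,L)=n+1,\qquad h^0(X,2L)=\binom{n+2}2-1.$$
This contradicts Lemma \ref{fujita}.
\end{proof}

\section{Proof of Theorem \ref{main}}

In this section, we combine the above results in the case $\lambda>0$.

\begin{proof}[Proof of Theorem \ref{main}]
Given $n\ge7$, choose the integer $l\ge1$ with $6l<n\le6l+6$. Put $a=3$ and $b=3l+1$. Then
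$$(a-1)(b-1)=6l<n\le9l+3=ab.$$
So $\lambda>0$, and $Y$ has a KE metric by Proposition \ref{existence}. Let $(M,\hat\omega)$ be as in Section 4, and put $\omega=\lambda\hat\omega$. By (\ref{chern}) and Lemma \ref{topology}, $M$ is simply connected, $H^2(M,\mathbb Z)\cong\mathbb Z$ and $[\omega]=2\pi c_1(M,\omega)$.

The volume of $Y\cap B_r$ with respect to $\omega_Y$ tends to zero with $r$. Choose $r$ so small that its volume with respect to $\lambda\omega_Y$ is less than $\epsilon$. Then choose $t$ small, and transfer $(\lambda\omega_t,J_t,\lambda g_t)$ to $(M,\omega)$ by the symplectomorphism of Proposition \ref{gluing}. Statement (1) follows from that proposition.

A homeomorphism preserves the rational Pontryagin classes by Novikov's theorem. So $M$ is not homeomorphic to a Fano manifold, by Proposition \ref{non-kahler}. A complex structure with K\"ahler form $\omega$ would be Fano, since $[\omega]=2\pi c_1(M,\omega)$. This proves (2).
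\end{proof}

\begin{proof}[Proof of Corollary \ref{entropy}]
Every compatible metric has volume $(2\pi)^nc_1^n/n!$. Put $f_0=\log(c_1^n/n!)$. By Blair's formula \cite{Bl92}, the mean value $\bar R$ of the scalar curvature of a compatible metric satisfies $\bar R\le2n$, with equality only if the metric is K\"ahler. On our manifold the inequality is therefore strict. The test function $f=f_0$ gives
$$\mu(g)\le\tfrac12\bar R+f_0-2n<f_0-n.$$

On the other hand, for $0<\epsilon\le\frac1{2n}$, Theorem \ref{main} gives a compatible metric with $\Ric(g)\ge(1-\epsilon)g$. For every normalized $f$, the sharp logarithmic Sobolev inequality of Bakry-\'Emery \cite{BE85} in dimension $2n$ reads
$$\int_M(f_0-f)e^{-f}dv_g\le\frac{2n-1}{4n(1-\epsilon)}\int_M|\nabla f|^2e^{-f}dv_g.$$
The constant is at most $\frac12$, and $R\ge2n(1-\epsilon)$. Hence $\mu(g)\ge f_0-n-n\epsilon$. Letting $\epsilon\to0$, we get the corollary.
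\end{proof}

\begin{rem}\label{curvature}
The sectional curvature in Theorem \ref{main} must blow up as $\epsilon\to0$. Indeed, the volume is fixed and the diameter is bounded by Myers' theorem. With bounded curvature, a subsequence of the metrics would converge in $C^{1,\alpha}$, modulo diffeomorphisms, to an Einstein metric on $M$ \cite{An90}. The almost complex structures would subconverge to a parallel one, and $M$ would be Fano. Thus control of the full curvature, which is built into the local theory of \cite{SW15,TZZ}, cannot be replaced by control of $\Ric$, $\nabla J$ and their derivatives.
\end{rem}

\section{Application to almost Ricci-flat manifolds}

In this section, we prove Theorem \ref{flat}. We take $(a,b)=(3,4)$ and $n=6$, so that $\lambda=0$. By Propositions \ref{existence} and \ref{gluing}, the simply connected $12$-manifold $M$ carries metrics $g_t$ of a fixed volume $v_1$ with
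$$\sup_M|\Ric(g_t)|_{g_t}\to0\quad{\rm as}~t\to0.$$
The diameter is bounded by the standard volume growth argument of Calabi and Yau.

\begin{lem}\label{diameter}
The diameter of $(M,g_t)$ is bounded as $t\to0$.
\end{lem}

\begin{proof}
Fix a point $o\in Y\setminus\overline B_r$. Near $o$ the metric $g_t$ does not depend on $t$. So the unit ball $B(o,1)$ of $g_t$ has volume at least some $v_0>0$. Fix $D>1$ such that
$$v_1\Big(1-\Big(\frac{D-1}{D+1}\Big)^{12}\Big)<v_0.$$
Suppose that some point $q$ has distance $D$ from $o$. Then $B(o,1)\subset B(q,D+1)\setminus B(q,D-1)$. By the Bishop-Gromov comparison theorem,
$$v_0\le v_1\Big(1-\Big(\frac{D-1}{D+1}\Big)^{12}+o(1)\Big)\quad{\rm as}~t\to0.$$
This is impossible for small $t$. Hence the diameter is at most $2D$.
\end{proof}

\begin{lem}\label{scalar}
Let $X$ be a closed smooth manifold with a homotopy equivalence $X\to M$ which preserves the rational Pontryagin classes. Then $X$ has no metric of non-negative scalar curvature.
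\end{lem}

\begin{proof}
Since $c_1(M,\hat\omega)=0$, both $M$ and $X$ are spin. By (\ref{index}) and Lemma \ref{hilbert}, the $\hat A$-genus of $X$ is $\pm P(0)=\pm2$. Thus every metric on $X$ has a non-zero harmonic spinor. If the scalar curvature is non-negative, this spinor is parallel by the Lichnerowicz formula.

Such a metric is irreducible. Indeed, if $X=X_1\times X_2$, then the generator $h$ of $H^2(X,\mathbb R)$ is pulled back from one factor, and $h^6\ne0$ forces the other factor to be a point. An irreducible simply connected Riemannian manifold with a parallel spinor has holonomy ${\rm SU}(k)$, ${\rm Sp}(k)$, $G_2$ or ${\rm Spin}(7)$ \cite{Wa89}. In dimension $12$ only ${\rm SU}(6)$ and ${\rm Sp}(3)$ are possible. So $X$ is K\"ahler with $c_1(X)=0$, which contradicts Proposition \ref{non-kahler}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Let $N=M\times T^k$ with $k=m-12$. Take the product of $g_t$ with a fixed flat metric on $T^k$. By Lemma \ref{diameter}, after a fixed rescaling these metrics have the required properties as $t\to0$.

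If $k=0$, then $N$ has no metric of non-negative scalar curvature by Lemma \ref{scalar}. In general, suppose that $N$ has a metric of non-negative Ricci curvature. By the Cheeger-Gromoll splitting theorem, its universal cover $M\times\mathbb R^k$ is isometric to $X\times\mathbb R^{k'}$, where $X$ is closed and has non-negative Ricci curvature. The diffeomorphism $X\times\mathbb R^{k'}\cong M\times\mathbb R^k$ gives a homotopy equivalence $X\to M$ which preserves the Pontryagin classes. This contradicts Lemma \ref{scalar}.
\end{proof}

\end{document}
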